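\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\title{On the Deligne-Simpson problem for wildly ramified $\ell$-adic sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{tm}{Theorem}
\newtheorem{lm}[tm]{Lemma}
\newtheorem{prop}[tm]{Proposition}
\newtheorem{rems}[tm]{Remarks}
\newtheorem{defi}[tm]{Definition}
\newtheorem{ex}[tm]{Example}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Ql}{\overline{\bf Q}_\ell}
\newcommand{\fin}{$\hspace{1cm}\Box$}
\begin{document}
\maketitle

\begin{abstract}
Over the algebraic closure of a finite field the Deligne-Simpson problem takes the following form: {\em which representations of the inertia groups at finitely many points of the projective line are the local monodromies of an irreducible $\ell$-adic local system?}

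Kostov's criterion for complex matrices with generic eigenvalues consists of a rank-lowering algorithm and a terminal inequality. We prove a necessary and sufficient criterion of the same shape for generic eigenvalues in every characteristic, for every position of the points and for arbitrary quasi-unipotent local monodromy, tame or wild. For arbitrary eigenvalues the criterion is still necessary, and it is sufficient outside an explicit borderline class. For tame data we solve the problem for all eigenvalues: the answer is the same as over ${\bf C}$.

The sheaves come from a Poincar\'e series whose Kloosterman terms vanish under the terminal inequality.\\

{\bf Key words:} generic eigenvalues, Swan conductor, Fourier transform, Poincar\'e series, Rankin-Selberg gamma factor.

{\bf AMS classification index:} 14F20, 11F70, 15A30
\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Formulation of the problem}

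The classical Deligne-Simpson problem (DSP) asks for an irreducible tuple of complex matrices from given conjugacy classes whose product is $I$. Such a tuple is a local system on a punctured sphere. We consider the same question on the projective line over $k=\overline{\bf F}_p$, where ramification can be wild.

Fix a prime $\ell\neq p$ and an isomorphism $\Ql\simeq{\bf C}$. For $x\in{\bf P}^1(k)$ let $I_x$ be the inertia group at $x$. A {\em local representation} is a continuous quasi-unipotent representation of $I_x$ on a finite-dimensional $\Ql$-space. It is a direct sum of representations $\rho\otimes J_l$, where $\rho$ is irreducible with finite image and $J_l$ is the tame unipotent Jordan block of size $l$. The $\rho$ which occur are its {\em constituents}. We call $R'$ {\em subordinate} to $R$, and write $R'\leq R$, if they have the same semisimplification and, for each $\rho$, the partition formed by the sizes $l$ in $R'$ is dominated by the one in $R$.

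\begin{defi}
A {\em datum} of rank $n\geq1$ is a family $R=(R_x)$ of local representations of dimension $n$, trivial outside a finite set $S$. A {\em solution} (resp. a {\em subordinate solution}) is a lisse $\Ql$-sheaf $V$ on $U={\bf P}^1\setminus S$ with $V_x\simeq R_x$ (resp. $V_x\leq R_x$) for all $x$. The datum is {\em solvable} if it has an irreducible solution.
\end{defi}

The problem is: {\em which data are solvable?}

\begin{rems}\label{tamerem}
1) After the choice of a generator of tame inertia, a tame datum is a tuple of conjugacy classes in $GL(n,{\bf C})$ whose eigenvalues are roots of unity of order prime to $p$. By Grothendieck's specialization theorem, an irreducible solution gives an irreducible tuple from these classes with product $I$. The converse is not formal, because the tame fundamental group of $U$ is in general a proper quotient of the free profinite group.

2) Quasi-unipotence is automatic for sheaves defined over a finite field.
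\end{rems}

\subsection{Generic eigenvalues}

The prime-to-$p$ part of a character of $I_x$ of finite order is a character of $\varprojlim\mu_N(k)$, a group independent of $x$. Denote by $\delta(R)$ the product over all $x$ of the prime-to-$p$ parts of $\det R_x$. By class field theory a datum of rank one is solvable if and only if $\delta(R)=1$. Hence $\delta(R)=1$ is necessary in any rank.

\begin{defi}
A datum of rank $n$ has {\em generic eigenvalues} if there is no datum $R'$ of rank $<n$ with $\delta(R')=1$ such that each $R'_x$ is contained in the semisimplification of $R_x$.
\end{defi}

For tame data this is the usual condition. For generic eigenvalues every subordinate solution is irreducible.

\subsection{The quantities $r_x$ and $\kappa$}

Let $m_{x,\rho,c}$ be the number of summands $\rho\otimes J_l$ of $R_x$ with $l\geq c$. Write $\Sw$ and $\Art$ for the Swan and Artin conductors, so that
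\begin{equation}\label{art}
\Art(R_x\otimes\rho^\vee)=\Sw(R_x\otimes\rho^\vee)+n\dim\rho-m_{x,\rho,1}.
\end{equation}
Set
\[ r_x=\min_\rho\ \Art(R_x\otimes\rho^\vee)/\dim\rho ,\]
the minimum being taken over the constituents of $R_x$. For a tame representation given by a matrix $M$ this is Kostov's quantity $\min_\lambda\rk(M-\lambda I)$. The terminal inequality is
\[ \sum_x r_x\geq 2n. \tag{$\omega_n$}\]

A {\em multiplicity vector (MV)} of rank $n\geq1$ is a family $m=(m_{x,\rho,c})_{x\in S}$ of non-negative integers with $\sum_{\rho,c}m_{x,\rho,c}\dim\rho=n$ for all $x\in S$. After reordering the indices $c$ it defines a datum, and we apply to $m$ the terms defined for data. If $m,m'$ define $R,R'$, of ranks $n,n'$, set
\[ \langle m,m'\rangle=(2-|S|)nn'-\sum_{x\in S}\Sw(R_x^\vee\otimes R'_x)+\sum_{x,\rho,c}m_{x,\rho,c}\,m'_{x,\rho,c}.\]
The {\em index of rigidity} is $\kappa(R)=\langle m,m\rangle=2n^2-\sum_x\Art(\End R_x)$. We set $g(R)=1-\kappa(R)/2$.

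\begin{defi}
A datum satisfying $(\omega_n)$ is {\em special} if its MV is a sum $A+B$ of two MVs with $\delta(A)=\delta(B)=1$, $\kappa(A)=0$ and $\langle A,B\rangle\geq-1$.
\end{defi}

\subsection{Formulation of the basic result}

Let $R$ have rank $n>1$ and violate $(\omega_n)$. In Section~\ref{psi} we define an operation $\Psi$, made of twists and Fourier transforms and depending only on $R$. It either {\em breaks down} or produces a datum $\Psi(R)$ of smaller rank. On tame data it is middle convolution, and the new rank is Kostov's number $n_1=\sum r_x-n$. Consider the conditions

\medskip
{\em i)} $\delta(R)=1$;

{\em ii)} the iteration of $\Psi$ does not break down, so it ends with a datum $R^*$ of some rank $n^*$ such that $n^*=1$ or $(\omega_{n^*})$ holds.

\begin{tm}\label{generic}
For every $p$ and $\ell\neq p$, a datum with generic eigenvalues is solvable if and only if it satisfies i) and ii).
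\end{tm}

\begin{tm}\label{nongeneric}
For arbitrary eigenvalues conditions i) and ii) are necessary for solvability. They are sufficient unless $R^*$ is special.
\end{tm}

\begin{tm}\label{tame}
A tame datum, with arbitrary eigenvalues and any set $S$, is solvable if and only if the complex DSP is solvable for the corresponding conjugacy classes.
\end{tm}

The theorems hold whatever choices are made in the definition of $\Psi$. They rest on the following existence theorem.

\begin{tm}\label{exist}
A datum satisfying $\delta(R)=1$ and $(\omega_n)$ has a subordinate solution which is defined over a finite field.
\end{tm}

\begin{ex}
Let $\rho$ be an irreducible local representation at $\infty$ of dimension $n$, with $\det\rho$ of $p$-power order and $\Sw(\rho\otimes\rho^\vee)>n^2$. By Theorem~\ref{generic} it is the local monodromy of a lisse sheaf on the whole affine line. The Katz-Gabber extension \cite{Ka2} allows an additional tame point.
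\end{ex}

\begin{rems}
1) Theorem~\ref{generic} extends to characteristic $p$ and to wild ramification the multiplicative version of the basic result of Kostov \cite{Ko}, which followed Simpson \cite{Si}. No hypothesis is made on the greatest common divisor of the multiplicities.

2) Over ${\bf C}$ the DSP is now solved for all eigenvalues. The additive version is due to Crawley-Boevey \cite{CB}. In the multiplicative one, sufficiency is due to Crawley-Boevey and Shaw \cite{CBS}, and necessity to Crawley-Boevey and Hubery \cite{CBH} and Shu \cite{Sh}; see also \cite{He}. We use this necessity theorem only for Theorem~\ref{tame}. For irregular connections see \cite{Hi}, \cite{JY} and \cite{KW}.

3) The operation $\Psi$ is the one of Katz \cite{Ka1} and Arinkin \cite{Ar}. Arinkin's argument uses Puiseux expansions, which have an $\ell$-adic counterpart when $p$ exceeds the rank. We replace them by an inequality of Bushnell and Henniart \cite{BH}, valid for all $p$.

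4) Existence for certain tame $\ell$-adic data follows from the trace formula counts of Deligne and Flicker \cite{DF} and of Yu \cite{Yu}; see also \cite{De}. Poincar\'e series are a classical means of globalizing local representations when extra ramification is allowed, see \cite{GL}. The link between Bessel functions and gamma factors is familiar from local converse theorems \cite{Ba}, \cite{Ch}. For $GL(2)$, Kloosterman sums with prescribed local components are studied in \cite{HPY}.

5) We do not decide solvability when $R^*$ is special and the datum is wild and has non-generic eigenvalues. Special data are the analogues of the two borderline families excluded over ${\bf C}$ in \cite{CBH} and \cite{Sh}. We expect them never to be solvable, but have no proof.
\end{rems}

\subsection{Plan of the paper}

Section~\ref{psi} defines $\Psi$. Section~\ref{global} deduces Theorem~\ref{exist} from a local statement, Proposition~\ref{local}, which is proved in Section~\ref{localproof}. In Section~\ref{deform} subordinate solutions are deformed into irreducible solutions. Section~\ref{end} contains the proofs of Theorems~\ref{generic}, \ref{nongeneric} and \ref{tame}.

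\section{The map $\Psi$}\label{psi}
\subsection{Laumon's result}

Call a {\em family} a collection $E=((\Phi_x)_{x\in{\bf A}^1(k)},E_\infty)$ of local representations, almost all of them zero. A perverse sheaf on ${\bf A}^1$ with quasi-unipotent local monodromy defines a family by its vanishing cycles and its monodromy at $\infty$. A datum defines the family $E(R)=((R_x/R_x^{I_x}),R_\infty)$, which determines $R$. If $V$ is a solution, $E(R)$ is the family of its middle extension.

We use stationary phase in the following form (\cite{Lau}, \S\S2.3--2.4). There is an exact autoequivalence $E\mapsto\hat E$ of the category of families, whose square is pull-back by $t\mapsto-t$, which takes the family of a perverse sheaf to that of its Fourier transform. One has
\begin{equation}\label{rankF}
\dim\hat E_\infty=\sum_x(\dim\Phi_x+\Sw\Phi_x)+\sum_s\max(s-1,0),
\end{equation}
where $s$ runs over the slopes of $E_\infty$, with multiplicities. If $E_\infty=\lambda^{\oplus n}$ for a tame character $\lambda$, then the slopes of $\hat E_\infty$ are $\leq1$, $\hat\Phi_y=0$ for $y\neq0$, and $\hat\Phi_0=\hat\lambda^{\oplus n}$ for a tame character $\hat\lambda$, trivial exactly when $\lambda$ is. An exact equivalence preserves the lengths of indecomposable summands, hence the relation $\leq$.

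If $\widehat{E(R)}=E(\hat R)$ for a datum $\hat R$, we say that $\hat R$ {\em is defined}.

\begin{lm}\label{fourier}
1) If $R$ is solvable and $n>1$, then $\hat R$ is defined.

2) Suppose that $\hat R$ is defined. Then each of the following holds for $R$ if and only if it holds for $\hat R$: solvability; existence of a subordinate solution; $\delta=1$.
\end{lm}

{\em Proof:}

$1^0$. The Fourier transform of the middle extension of an irreducible solution is a simple perverse sheaf. It is not punctual if $n>1$ or if $\hat R$ is defined, so it is then the middle extension of an irreducible lisse sheaf. This proves 1) and, by symmetry, the first assertion of 2).

$2^0$. Let $V'$ be a subordinate solution of $\hat R$. Adding skyscraper sheaves to its middle extension gives a perverse sheaf whose family is $\leq E(\hat R)$. Its inverse transform $K$ has a family $\leq E(R)$. Let $V$ be the generic local system of $K$. It has rank $n$, and $V_\infty\leq R_\infty$. At a finite point the non-unipotent parts of $V_x$ and $\Phi_x(K)$ coincide. On the unipotent part of $V_x$ the logarithm of monodromy satisfies ${\cal N}^j={\rm var}\circ{\cal N}^{j-1}\circ{\rm can}$. So its rank is at most that of ${\cal N}^{j-1}$ on the unipotent part of $R_x/R_x^{I_x}$, which is that of ${\cal N}^j$ on the unipotent part of $R_x$. Hence $V_x\leq R_x$.

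$3^0$. Extend $\delta$ to the Grothendieck group of families. It is trivial on classes of perverse sheaves, and these generate its kernel. Indeed, by \cite{Ka2} a local representation with finite image extends to a sheaf with one more singular point, which is tame. Using these sheaves, Kummer sheaves, skyscrapers and the constant sheaf, one reduces any class to $[\lambda]-[1]$ at one point, with $\lambda$ tame, and then $\delta=\lambda$. The kernel of $\delta$ is therefore stable under $E\mapsto\hat E$. \fin

\subsection{How to lower the rank}

\begin{lm}\label{minimal}
Let $\rho$ be irreducible of dimension $d>1$, with slope $s$ minimal among its twists by characters. Then for every irreducible $\sigma$
\[ \frac{\Art(\sigma\otimes\rho^\vee)}{d\,\dim\sigma}\geq\max(1,\min(s,2)).\]
\end{lm}

{\em Proof:} Descend $\rho$ to a local field $K$ with finite residue field, where it cuts out a finite Galois extension with group $G$. Since $d>1$, one has $s>0$.

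We first show that $s\notin{\bf Z}$. Suppose the contrary. Let $L$ be the fixed field of the last ramification group $G^s$, which is abelian, and let $\eta$ be a character of $G^s$ occurring in $\rho$. As $s$ exceeds all jumps of $L/K$, the norm identifies $U_L^{s'}/U_L^{s'+1}$ with $U_K^s/U_K^{s+1}$, where $s'$ is the image of $s$ under Herbrand's function (\cite{Se}, Ch.~V, \S6). By class field theory some character $\chi$ of the inertia group of $K$ agrees with $\eta$ on the $s$-th ramification group. Then $\rho\otimes\chi^{-1}$ has slope $<s$, a contradiction.

By \cite{BH}, for $\rho$ of minimal slope one has $\Sw(\sigma\otimes\rho^\vee)\geq\frac s2\,d\dim\sigma$. The space of invariants of $\sigma\otimes\rho^\vee$ is zero unless $\sigma\simeq\rho$, when it is a line. So the left side of the lemma is at least $1-d^{-2}+s/2$. It remains to use $s\in\frac1d{\bf Z}\setminus{\bf Z}$ and $\frac1{2d}\geq d^{-2}$. \fin

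\medskip
Now let $n>1$ and $\sum r_x<2n$. Choose constituents $\rho_x$ realizing the minima $r_x$. Twisting by a sheaf of rank one and changing the coordinate affect neither the numbers $r_x$ nor the properties in Lemma~\ref{fourier}.

{\em Case 1) All $\rho_x$ are characters.} Take $\infty\notin S$. Twist by the sheaf of rank one which is tame at $\infty$ and has monodromy $\rho_x^{-1}$ at each finite $x$. Now $R_\infty=\lambda^{\oplus n}$. By (\ref{rankF}) the transformed family has rank $A=\sum r_x<2n$, and $\hat\Phi_0=\hat\lambda^{\oplus n}$. If $\hat R$ is defined, then necessarily $\lambda\neq1$ and $\hat R_0=\hat\lambda^{\oplus n}\oplus1^{\oplus(A-n)}$. Twist by the Kummer sheaf with monodromy $\hat\lambda^{-1}$ at $0$ and transform again. The result is $\Psi(R)$, of rank $A-n<n$.

{\em Case 2) Some $\rho_x$ has dimension $>1$.} By Lemma~\ref{minimal}, $r_x\geq n$ at such a point, so there is only one. Move it to $\infty$. Twist so that $\rho_x=1$ for finite $x$ and $\rho_\infty$ has minimal slope $s$. As $r_\infty<2n$, the lemma gives $s<2$. For every constituent $\sigma$ of $R_\infty$ one has
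\[ \frac{\Art(\sigma\otimes\rho_\infty^\vee)}{\dim\sigma\,\dim\rho_\infty}\geq\max(1,{\rm slope}\,\sigma).\]
This follows from the lemma if the slope of $\sigma$ is $\leq s$. Otherwise all slopes of $\sigma\otimes\rho_\infty^\vee$ equal that of $\sigma$. Hence the last sum in (\ref{rankF}) is $\leq r_\infty-n$. We set $\Psi(R)=\hat R$; its rank is $\leq\sum r_x-n<n$.

In both cases $\Psi$ {\em breaks down} if one of the transforms is not defined.

\section{Proof of Theorem \protect\ref{exist}}\label{global}
\subsection{The basic technical tool}

Let $G=GL(n)$ and let $N$ be its upper unitriangular subgroup; $G_i$ and $N_i$ are the same groups in size $i$. An additive character $\psi$ defines the character $\psi(u)=\psi(\sum u_{\alpha,\alpha+1})$ of $N$. For $0<i<n$, $g\in G_i$ and an $i\times(n-i)$-matrix $X$ set
\[ w(g)=\begin{pmatrix}0&I_{n-i}\\ g&0\end{pmatrix},\qquad u(X)=\begin{pmatrix}I_i&X\\0&I_{n-i}\end{pmatrix},\qquad\theta=\frac in.\]
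Let $K$ be a local field of characteristic $p$, with valuation $v$ and integers ${\cal O}$. For $f\in C_c^\infty(N(K)\backslash G(K),\psi)$ and $a\in K^*$ set
\[ \Theta_a(g)=\int f(a\,w(g)u(X))\,\psi(-X_{i,1})\,dX.\]
The integrand has compact support, because $X\mapsto N\,w(g)u(X)$ is a closed embedding.

In the next statement $\psi$ has conductor ${\cal O}$, and $R$ is a single local representation of dimension $n$, with invariants $r$ and $m_{\rho,c}$. Its constituents are assumed to extend to representations of the Weil group of $K$ with finite image. Their determinants are viewed as characters of ${\cal O}^*$.

\begin{prop}\label{local}
There exist an element $h$ of the Bernstein centre of $G(K)$ and a function $f^0\in C_c^\infty(N(K)\backslash G(K),\psi)$ such that, with $f=hf^0$, the following holds.

a) Let $(\sigma,{\cal N})$ be a Weil-Deligne representation of dimension $n$. If $h$ does not vanish at the cuspidal support corresponding to $\sigma^{ss}$, then the local representation defined by $(\sigma,{\cal N})$ is subordinate to $R$.

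b) One has $f(aI)=0$ if $v(a)\neq0$, and $f(aI)=C\det R(a)$ if $v(a)=0$, where $C\neq0$.

c) If $\Theta_a\not\equiv0$, then $-v(a)\geq\theta r$. In case of equality the numbers $\theta m_{\rho,c}$ are integers, so they define a local representation $\theta R$ of dimension $i$, and
\[ \Theta_a(bg)=\det(\theta R)(b)\,\Theta_a(g)\qquad(b\in{\cal O}^*).\]
\end{prop}

\subsection{Proof of the theorem itself}

$1^0$. We may assume that there is no $\theta\in(0,1)$ for which $\theta m$ is an MV with $\delta(\theta m)=1$. Indeed, the least such $\theta$ is of the form $1/e$ with $e\in{\bf N}$. The datum $\theta R$ satisfies the hypotheses of the theorem, and the sum of $e$ copies of a subordinate solution of $\theta R$ is one of $R$.

Choose the coordinate and $q$ so that $S\subset{\bf A}^1({\bf F}_q)$ and all constituents extend to the local Weil groups of $F={\bf F}_q(t)$ with finite image. Let ${\mathbb A}$ be the ring of ad\`eles and $\psi$ the character of ${\mathbb A}/F$ defined by $dt$. Its conductor is ${\cal O}_v$ at finite places and $t^{-2}{\cal O}_\infty$ at $\infty$. Set ${\cal K}_v=G({\cal O}_v)$ for finite $v$, and ${\cal K}_\infty=D\,G({\cal O}_\infty)D^{-1}$ with $D=\diag(t^2,t^4,\ldots,t^{2n})$.

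For $v\in S$ take $f_v$ from Proposition~\ref{local}. For $v\notin S$ let $f_v$ be supported on $N(F_v){\cal K}_v$, with $f_v(uy)=\psi(u)$ for $y\in{\cal K}_v$. Set $f=\otimes f_v$ and
\[ {\cal P}(y)=\sum_{\gamma\in N(F)\backslash G(F)}f(\gamma y).\]
This is a compactly supported function on $G(F)\backslash G({\mathbb A})$. We show that it is not zero.

$2^0$. By the Bruhat decomposition,
\begin{equation}\label{kuz}
\int_{N(F)\backslash N({\mathbb A})}{\cal P}(u)\psi(u)^{-1}du=\sum_\gamma\int_{N_\gamma(F)\backslash N({\mathbb A})}f(\gamma u)\psi(u)^{-1}du ,
\end{equation}
where $\gamma$ runs over monomial matrices and $N_\gamma=N\cap\gamma^{-1}N\gamma$. The sum is finite. A term vanishes unless $\psi(\gamma u\gamma^{-1})=\psi(u)$ on $N_\gamma({\mathbb A})$, which forces $\gamma$ to be block anti-diagonal with scalar blocks.

By b), a scalar $\gamma=aI$ contributes only if $a\in{\bf F}_q^*$. Its contribution is a fixed non-zero constant times $\prod_x\det R_x(a)$. By class field theory this product is $1$, because $\delta(R)=1$. So the scalar terms have a non-zero sum.

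$3^0$. Every other such $\gamma$ is uniquely of the form $a\,w(g)$, with $0<i<n$. Its term equals
\[ \int_{(N_i\cap g^{-1}N_ig)(F)\backslash N_i({\mathbb A})}\ \prod_v\Theta_{a,v}(gu)\,\psi(u)^{-1}du .\]
Fix $i$ and $a$, and suppose that no $\Theta_{a,v}$ vanishes identically.

Let $v\notin S$ be finite, and let $a\,w(g)u(X)\in N(F_v){\cal K}_v$. The determinant $\pm a^n\det g$ is a unit and the lower left $i\times i$ minor $a^i\det g$ is integral. Hence $-v(a)\geq0$. In case of equality the minor is a unit, and Cramer's rule applied to the last $i$ rows $(ag,agX)$ shows that $X$ is integral. Then $\Theta_{a,v}(g)$ is a constant times $f_v(a\,w(g))$, so it is unchanged when $g$ is multiplied by a unit. At $\infty$ the same argument, after conjugation by $D$, gives $-v(a)\geq-2i$, with the same conclusion in case of equality.

Together with c), the product formula yields
\[ 0=-\sum_v\deg(v)\,v(a)\geq\theta\sum_{x\in S}r_x-2i=\theta\Bigl(\sum_{x\in S}r_x-2n\Bigr)\geq0 .\]
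So there is equality at every place, and $\theta m$ is an MV. Replacing $g$ by $bg$, with $b\in{\bf F}_q^*$, permutes the terms with the given $i$ and $a$, and multiplies each of them by $\prod_x\det(\theta R_x)(b)$. By $1^0$ this character of ${\bf F}_q^*$ is non-trivial. Hence these terms add up to zero, and (\ref{kuz}) is non-zero.

$4^0$. Thus $\otimes_{x\in S}h_x$ acts non-trivially on the smooth vectors of $L^2(G(F)\backslash G({\mathbb A}))$ fixed by $\prod_{v\notin S}{\cal K}_v$. By the spectral decomposition \cite{MW}, there is an irreducible representation $\pi$, unramified outside $S$, with $h_x(\pi_x)\neq0$ for all $x\in S$, which is a subquotient of a representation induced from cuspidal automorphic representations $\pi_j$ of groups $GL(n_j)$.

Lafforgue's theorem \cite{La} attaches to each $\pi_j$ a lisse Weil sheaf on $U$, compatibly with the local Langlands correspondence at all places. By a), the direct sum of these sheaves is a subordinate solution. \fin

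\section{Proof of Proposition \protect\ref{local}}\label{localproof}

In this section algebraic groups stand for their $K$-points, $P$ is the subgroup of matrices with last row $(0,\ldots,0,1)$, and the residue field is ${\bf F}_q$.

\subsection{Some lemmas}

Let $m_\rho=\sum_cm_{\rho,c}$. Fix an extension $\tilde\rho$ of each constituent to the Weil group. Let $\chi_z$ be the unramified character taking the value $z$ at a uniformizer. Under the local Langlands correspondence \cite{LRS}, the parameters
\[ \bigoplus_\rho\ \bigoplus_{\alpha=1}^{m_\rho}\ \tilde\rho\otimes\chi_{z_{\rho,\alpha}}\]
are the cuspidal supports in one Bernstein block ${\mathfrak s}$. Since $\tilde\rho$ is irreducible on inertia, it has no unramified self-twist. So the centre of ${\mathfrak s}$ is the tensor product over $\rho$ of the rings of symmetric Laurent polynomials in $z_{\rho,1},\ldots,z_{\rho,m_\rho}$. Let $\mu$ be the Plancherel measure on the tempered representations in ${\mathfrak s}$.

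Consider one set of variables $z_1,\ldots,z_m$, divided into consecutive groups of sizes ${\bf m}=(m_1,m_2,\ldots)$. Write $\alpha\sim\beta$ for indices in the same group, and set
\[ T_{\bf m}(\varphi)=\CT\Bigl[\varphi\ \prod_{\alpha<\beta}(1-z_\alpha/z_\beta)\Big/\prod_{\alpha<\beta,\ \alpha\not\sim\beta}(1-qz_\alpha/z_\beta)\Bigr].\]
Here $\CT$ is the constant term of the expansion in the region $|z_1|\ll\ldots\ll|z_m|$. For a Laurent polynomial $\varphi$ it is a polynomial in $q$, and $T_{\bf m}(1)=1$. When all groups have size $1$ we write $T$.

\begin{lm}\label{planch}
On the centre of ${\mathfrak s}$ the functional $\varphi\mapsto\int\varphi\,d\mu$ is a non-zero multiple of $\otimes_\rho T$.
\end{lm}

\begin{lm}\label{hlemma}
There is a symmetric Laurent polynomial $h_{\bf m}$ with $T(h_{\bf m}\varphi)=T_{\bf m}(\varphi)$ for all symmetric $\varphi$. If the multiset $\{z_\alpha\}$ is a union of strings $\{y,qy,\ldots,q^{l-1}y\}$ and $h_{\bf m}(z)\neq0$, then the partition formed by the lengths $l$ is dominated by the dual of ${\bf m}$.
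\end{lm}

\begin{lm}\label{residue}
Let $e\in{\bf Z}$ and $y_1,\ldots,y_t\in{\bf C}$. Expand
\[ \varphi=\prod_{\alpha=1}^m\Bigl(z_\alpha^e\prod_{j=1}^t\frac{z_\alpha-qy_j}{z_\alpha-y_j}\Bigr)\]
in powers of the $y_j/z_\alpha$. If $T_{\bf m}(\varphi)\neq0$, there are integers $0\leq t_c\leq m_c$ such that $\sum t_c\leq t$ and $\sum_c(m_c-t_c)(e-t_c)\leq0$.
\end{lm}

\begin{lm}\label{tree}
Let $\nu\neq0$ be a rational combination of irreducible local representations, of total dimension $0$. Then some $\rho$ with negative coefficient in $\nu$ satisfies $\Sw(\nu\otimes\rho^\vee)\geq0$.
\end{lm}

The lemmas are proved in Subsection~\ref{lemmaproofs}. We also use three standard facts.

A) Tempered representations of $G$ are generic, and $\int_{N\backslash P}|W|^2$ is an invariant squared norm on the Whittaker model \cite{Be}.

B) Let $W$ and $W'$ be Whittaker functions, for $\psi$ and $\psi^{-1}$, of irreducible generic representations $\pi$ of $G$ and $\tau$ of $G_i$. Let ${\cal X}_0$ be the space of matrices $X$ with zero first column. The functional equation (\cite{JPS2}, Theorem 2.7), after the change of variables $g\mapsto w_i\,{}^tg^{-1}$ with $w_i$ the longest permutation, reads
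\begin{multline*}
\int_{N_i\backslash G_i}\int_{{\cal X}_0}W(w(g)u(X))W'(g)|\det g|^{s-1+\frac{n-i}2}dX\,dg\\
=\pm\gamma(s,\pi\times\tau,\psi)\int_{N_i\backslash G_i}W(\diag(g,I))W'(g)|\det g|^{s-\frac{n-i}2}dg .
\end{multline*}
The sign depends only on $\tau$, and the left side converges for ${\rm Re}\,s\ll0$. For each value of $|\det g|$ its integrand is supported in a compact set determined by an open subgroup fixing $W$ (\cite{JPS2}, \S2.6).

C) A function in $C_c^\infty(N_i\backslash G_i,\psi)$ which pairs to zero with all $W'$, for all $\tau$, is zero (\cite{JPS1}, Lemme 3.5).

\subsection{Proof of the proposition itself}

$1^0$. Let $h$ be zero outside ${\mathfrak s}$ and equal to $\otimes_\rho h_{{\bf m}_\rho}$ on ${\mathfrak s}$, where ${\bf m}_\rho=(m_{\rho,c})_c$. A summand $\rho\otimes J_l$ of a Weil-Deligne representation gives a string of length $l$. So a) follows from Lemma~\ref{hlemma}.

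$2^0$. We construct $f$ from Howe vectors (cf.\ \cite{Ba}). Let ${\mathfrak p}$ be the maximal ideal of ${\cal O}$. For $l\geq1$ let $H_l$ be the group of matrices $y$ with $(y-I)_{\alpha\beta}\in{\mathfrak p}^{l(1+2\alpha-2\beta)}$. It has the character $\psi_l(y)=\psi(\sum y_{\alpha,\alpha+1})$. It is the product of $N\cap H_l$ and of a lower-triangular subgroup of $I+{\mathfrak p}^lM_n({\cal O})$. Let $A_l$ denote averaging of right translates against $\psi^{-1}$ over $N\cap H_l$. If a Whittaker function $W$ is fixed by $I+{\mathfrak p}^lM_n({\cal O})$, then $A_lW$ is a $\psi_l$-eigenvector and $A_lW(I)=W(I)$.

The restriction to $P$ of a $\psi_l$-eigenvector is supported on $N(P\cap H_l)$. Indeed, suppose that it does not vanish at $\diag(g,1)$. Translation by the last column of $N\cap H_l$ shows that the last row of $g$ satisfies the congruences defining $H_l$. One can then clear this row and continue by induction. By A), a tempered $\pi$ therefore has at most one $\psi_l$-eigenvector $W_{\pi,l}$ with $W_{\pi,l}(I)=1$. Its restriction to $P$ and its norm do not depend on $\pi$.

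The tempered representations in ${\mathfrak s}$ form finitely many induced families, and in each family the restriction to $H_l$ is constant. So we can fix $l$ so large that $W_\pi=W_{\pi,l}$ exists for all of them. Set
\[ f(y)=\int h(\pi)W_\pi(y)\,d\mu(\pi),\]
and define $f^0$ in the same way with $h=1$. Then $f=hf^0$.

$3^0$. These functions have compact support modulo $N$. Let $\epsilon$ be the idempotent of $(H_l,\psi_l)$. By the Plancherel formula \cite{Wa}, the function
\[ \varphi(y)=\int h(\pi)\,(\pi(y)W_\pi,W_\pi)\,d\mu(\pi)\]
is a multiple of $(h\epsilon)(y^{-1})$, so it has compact support. For given $y$ and large $l'$ one has $A_{l'}\pi(y)W_\pi=W_\pi(y)W_{\pi,l'}$ for all $\pi$. As $A_{l'}$ is an orthogonal projection,
\[ (A_{l'}\pi(y)W_\pi,W_\pi)=W_\pi(y)\,\|W_{\pi,l'}\|^2 .\]
Hence $f(y)$ is a positive multiple of $\int_{N\cap H_{l'}}\varphi(uy)\psi(u)^{-1}du$, and $f$ is supported in $N\cdot{\rm supp}\,\varphi$.

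$4^0$. The central character $\omega_\pi(a)$ is a constant times $\prod z_{\rho,\alpha}^{\,v(a)\dim\rho}$, and it equals $\det R(a)$ on units. Since $f(aI)=\int h(\pi)\omega_\pi(a)\,d\mu$, part b) follows from Lemmas~\ref{planch} and \ref{hlemma}.

$5^0$. We reduce c) to a statement about
\[ {\cal I}(\tau)=\int h(\pi)\,\omega_\pi(a)\,\gamma(s,\pi\times\tau,\psi)\,d\mu(\pi)\qquad({\rm Re}\,s\ll0).\]
Let ${\cal U}$ be a compact open subgroup of the space of matrices $X$ supported on the first column. Define $B(g)$ like $\Theta_a(g)$, but integrating only over ${\cal U}+{\cal X}_0$. On any given compact set of $g$ one has $B=\Theta_a$ once ${\cal U}$ is large. So it is enough to prove c) for $B$.

Set $W^{\cal U}_\pi=\int_{\cal U}\psi(-X_{i,1})\,\pi(u(X))W_\pi\,dX$. These vectors are fixed by a common open subgroup. Their restriction to $P$ is independent of $\pi$ and has compact support modulo $N$. By the support statement in B), and because $|\det|$ takes finitely many values on the support of $f$, one has $B\in C_c^\infty(N_i\backslash G_i,\psi)$. Apply B) to $W_\pi^{\cal U}$ and integrate over $\pi$, separately for each power of $q^s$. This gives
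\[ \int_{N_i\backslash G_i}B(g)W'(g)|\det g|^{s-1+\frac{n-i}2}dg=C(W')\,{\cal I}(\tau).\]

Let $\sigma$ be the semisimple Weil parameter of $\tau$. We shall prove:

\smallskip
$(*)$ {\em If ${\cal I}(\tau)\not\equiv0$, then $-v(a)\geq\theta r$. In case of equality all $\theta m_{\rho,c}$ are integers, and the restriction of $\sigma^\vee$ to inertia is the semisimplification of $\theta R$.}
\smallskip

In the case of equality $\omega_\tau^{-1}=\det(\theta R)$ on ${\cal O}^*$. So c) follows from $(*)$ by applying C) to $B(g)$ and to $B(bg)-\det(\theta R)(b)B(g)$.

$6^0$. Let $t_\rho$ be the multiplicity of $\rho$ in the restriction of $\sigma^\vee$ to inertia. The gamma factor is multiplicative and agrees with the Galois one \cite{LRS}. Consider the factor belonging to $\tilde\rho\otimes\chi_z\otimes\sigma$. Its epsilon factor is a constant times $z^{\Art(\rho\otimes\sigma)}$. Each of the $t_\rho$ Frobenius eigenvalues $\xi$ on the inertia invariants of $\tilde\rho\otimes\sigma$ contributes to the ratio of $L$-factors the term
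\[ \frac{1-z\xi q^{-s}}{1-(z\xi q^{1-s})^{-1}}=-\xi q^{-s}\,z\,\frac{z-qy}{z-y},\qquad y=q^{s-1}/\xi .\]
For ${\rm Re}\,s\ll0$ the numbers $y$ are small. By Lemmas~\ref{planch} and \ref{hlemma}, ${\cal I}(\tau)$ is thus a multiple of the product over $\rho$ of the expressions $T_{{\bf m}_\rho}(\varphi)$ of Lemma~\ref{residue}, with $t=t_\rho$ and
\begin{equation}\label{exponent}
e=e_\rho=\Sw(\rho\otimes\sigma)+(i+v(a))\dim\rho .
\end{equation}

$7^0$. Suppose that ${\cal I}(\tau)\not\equiv0$, and let $\rho$ be a constituent with $t_\rho\leq\theta m_\rho$. Write $m_c=m_{\rho,c}$, so that $m_1$ is the largest. Take the $t_c$ of Lemma~\ref{residue}, and set $\theta_c=t_c/m_c$ and $\theta'=\sum t_c/m_\rho$. Then $\theta'\leq\theta<1$. By the lemma and by concavity,
\[ e_\rho\,m_\rho(1-\theta')\leq\sum_cm_c^2\theta_c(1-\theta_c)\leq m_1\sum_cm_c\theta_c(1-\theta_c)\leq m_1m_\rho\,\theta'(1-\theta').\]
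Hence
\begin{equation}\label{ebound}
e_\rho\leq\theta m_{\rho,1},
\end{equation}
and equality forces $t_\rho=\theta m_\rho$ and $t_c=\theta m_{\rho,c}$ for all $c$.

$8^0$. Set $\nu=[\sigma^\vee]-\theta[R]$ on inertia. If $\nu\neq0$, take $\rho$ from Lemma~\ref{tree}; it is a constituent of $R$ with $t_\rho<\theta m_\rho$. If $\nu=0$, take any constituent. In both cases (\ref{exponent}), (\ref{ebound}) and (\ref{art}) give
\[ -v(a)\dim\rho\geq\theta\bigl(\Sw(R\otimes\rho^\vee)+n\dim\rho-m_{\rho,1}\bigr)\geq\theta r\dim\rho .\]
The first inequality is strict if $\nu\neq0$. If $-v(a)=\theta r$, then $\nu=0$ and (\ref{ebound}) is an equality for every $\rho$, so all $\theta m_{\rho,c}$ are integers. This proves $(*)$. \fin

\subsection{Proofs of the lemmas}\label{lemmaproofs}

{\em Proof of Lemma \ref{hlemma}:} Let $\Sym$ be the sum over all permutations of the variables, and set
\[ \Delta=\prod_{\alpha\neq\beta}\frac{1-z_\alpha/z_\beta}{1-qz_\alpha/z_\beta},\qquad
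h'_{\bf m}=\Sym\Bigl[\prod_{\alpha>\beta}\frac{1-qz_\alpha/z_\beta}{1-z_\alpha/z_\beta}\prod_{\alpha<\beta,\ \alpha\sim\beta}(1-qz_\alpha/z_\beta)\Bigr].\]
The function $h'_{\bf m}$ is a symmetric Laurent polynomial. Regard $q$ as a formal variable. Symmetrization gives, for symmetric $\varphi$,
\begin{equation}\label{symm}
m!\,T_{\bf m}(\varphi)=\CT[\varphi\,h'_{\bf m}\Delta].
\end{equation}
When all groups have size $1$, $h'_{\bf m}$ is the constant $[m]!=\prod_{j\leq m}\frac{1-q^j}{1-q}$, see \cite{Mac}. Hence $T(h'_{\bf m}\varphi)=[m]!\,T_{\bf m}(\varphi)$. This is an identity between polynomials in $q$, and we set $h_{\bf m}=h'_{\bf m}/[m]!$.

For the second assertion we may take the strings in general position, so that the $z_\alpha$ are distinct. A term of $\Sym$ is non-zero only if $z_\beta=qz_\alpha$ always implies $\alpha<\beta$ and $\alpha\not\sim\beta$. The nilpotent matrix whose Jordan chains are the strings is then strictly block-triangular of type ${\bf m}$. So it lies in the closure of the Richardson orbit, whose Jordan type is dual to ${\bf m}$. \fin

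\medskip
{\em Proof of Lemma \ref{planch}:} By \cite{BK}, the block ${\mathfrak s}$ has a type whose Hecke algebra is the tensor product of the affine Hecke algebras of the groups $GL(m_\rho)$. Their parameter is $q$, as $\tilde\rho$ has no unramified self-twist. By \cite{BHK} (see also \cite{AP}), $\mu$ corresponds up to a constant to the Plancherel measure of the canonical trace ${\rm Tr}$ of this algebra. So it suffices to treat one factor.

Let $\epsilon_+$ and $\epsilon_-$ be the idempotents of the trivial and the sign character of the finite Hecke algebra. Every tempered module is induced from twists of Steinberg modules, so it contains the sign character exactly once. Hence $\int\varphi\,d\mu$ is a fixed non-zero multiple of ${\rm Tr}(\varphi\epsilon_-)$.

By (\ref{symm}), Macdonald's spherical Plancherel formula \cite{Mac} says that ${\rm Tr}(\varphi\epsilon_+)/{\rm Tr}(\epsilon_+)$ is $T(\varphi)$ with $q$ replaced by $q^{-1}$. This holds for all prime powers, so it holds in the generic Hecke algebra, with generators normalized to have eigenvalues $q^{1/2}$ and $-q^{-1/2}$. The substitution $q^{1/2}\mapsto-q^{-1/2}$ extends to an automorphism fixing these generators and the Bernstein elements. It commutes with ${\rm Tr}$ and exchanges $\epsilon_+$ and $\epsilon_-$. Hence ${\rm Tr}(\varphi\epsilon_-)/{\rm Tr}(\epsilon_-)=T(\varphi)$. \fin

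\medskip
{\em Proof of Lemma \ref{residue}:} By homogeneity $T_{\bf m}(\varphi)$ is a polynomial in the $y_j$, so we may take them in general position. It is an integral against $\prod dz_\alpha/z_\alpha$ over circles with $|y_j|\ll|z_1|\ll\ldots\ll|z_m|$. Shrink the circles in the order $z_1,z_2,\ldots$ to circles with $|z_1|\ll\ldots\ll|z_m|\ll|y_j|$.

Suppose that a residue has been taken at $z_\alpha=y_j$. For $\beta>\alpha$ the pole $z_\beta=y_j$ is then cancelled by $1-z_\alpha/z_\beta$, and the possible pole $z_\beta=qy_j$ is cancelled by the numerator of $\varphi$. So we obtain a sum of terms in which some variables sit at distinct points $y_j$ and the others run over the small circles. Let $t_c$ variables of the $c$-th group be of the first kind; then $\sum t_c\leq t$.

Multiply all small radii by $\eta\to0$, which does not change the term. The factor of a pair $\alpha<\beta$ stays bounded unless $\alpha\sim\beta$ and the two variables are of different kinds, when it is $O(\eta^{-1})$. Hence the term is $O(\eta^b)$ with $b=\sum_c(m_c-t_c)(e-t_c)$, and it vanishes if $b>0$. \fin

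\medskip
{\em Proof of Lemma \ref{tree}:} Let $I^u$ be the upper ramification groups. By Clifford's theorem the restrictions to $I^u$ of two irreducible representations are either disjoint or proportional. Proportionality divides the support of $\nu$ into classes. There is one class for large $u$, and the partition becomes finer as $u$ decreases. Call the dimension of the part of $\nu$ in a class its {\em mass}.

Start with the whole support, of mass $0$. At each refinement, and finally at the refinement into single elements, choose a subclass of mass $\leq0$. We arrive at a representation $\rho$ with negative coefficient. For each $u>0$, $\dim\Hom_{I^u}(\rho,\nu)$ is a positive multiple of the mass of the class of $\rho$. As $\dim\nu=0$,
\[ \Sw(\nu\otimes\rho^\vee)=-\int_0^\infty\dim\Hom_{I^u}(\rho,\nu)\,du\geq0.\qquad\Box\]

\section{From subordinate to irreducible solutions}\label{deform}

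The next statement is an $\ell$-adic counterpart of the dimension estimates of \cite{CBS}.

\begin{prop}\label{smoothing}
Let $R$, with MV $m$, have a subordinate solution $V^0$. Then $R$ is solvable in each of the following cases:

1) $V^0$ is irreducible;

2) $g(m)>\sum g(m^j)$ whenever $m$ is a sum of at least two solvable MVs $m^j$.
\end{prop}

{\em Proof:}

$1^0$. We may assume $S\neq\emptyset$. Choose a lattice in $V^0$ over a finite extension $E$ of ${\bf Q}_\ell$, which we enlarge when necessary. Open subgroups of $\pi_1(U)$ have finite $H^1$ modulo $\ell$. So the ring of framed deformations of the residual representation, with determinant $\det V^0$, is noetherian \cite{Maz}. Let ${\cal Y}$ be the spectrum of its generic fibre. Its completed local rings describe deformations in characteristic zero (\cite{Ki}, \S2.3). Since $U$ is an affine curve there are no obstructions, and ${\cal Y}$ is regular of dimension $n^2-1-\chi(U,\End^0V^0)$. Here $\End^0$ denotes the traceless part.

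In all these deformations $I_x$ acts through one group $Q_x\rtimes{\bf Z}_\ell$, with $Q_x$ finite. The variety of representations of $Q_x\rtimes{\bf Z}$ with given determinant is smooth of dimension $n^2-1$. Those subordinate to $R_x$ form the closure of an orbit of codimension $\dim\End_{I_x}R_x-1$. By the Grothendieck-Ogg-Shafarevich formula, every component of the closed set of subordinate solutions in ${\cal Y}$ has dimension at least $n^2+1-\kappa(R)$. Let $Y$ be a reduced component through $V^0$.

$2^0$. Pass to a finite \'etale cover of a dense open part of $Y$. We may then assume that $Y$ is regular, that the local monodromies have constant types $R'_x\leq R_x$, and that there is a filtration by subbundles which is a composition series at every point.

The kernels of the powers of the logarithm of monodromy, taken constituent by constituent, give a canonical $I_x$-stable {\em local flag}. Its quotients are $\rho^{\oplus m'_{x,\rho,c}}$, where $m'$ is the MV of $R'$. We may assume that its position relative to the composition series is constant too.

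Let $V$ be a closed point of $Y$, with composition factors $V^j$. The local flags induce flags on the $V^j$, whose multiplicities are MVs $m^j$ with sum $m'$. Each $V^j$ is a subordinate solution of $m^j$.

$3^0$. Let $\varepsilon=\dim\End_{\pi_1(U)}V$. Let $H\subset H^1(U,\End V)$ be the space of classes which are trivial on all $I_x$. It has dimension $2\varepsilon-\kappa(R')$, and Poincar\'e duality gives it a symplectic form $\Omega$. The tangent space of $Y$ maps onto a subspace $L\subset H$ with $\dim L\geq\varepsilon+1-\kappa(R)$. From $2\dim L\leq\dim H+\rk(\Omega|_L)$ we get
\begin{equation}\label{lower}
\rk(\Omega|_L)\geq2g(R)+\kappa(R')-\kappa(R).
\end{equation}
Here $\kappa(R')\geq\kappa(R)$, with equality only if $R'=R$. If $V$ is irreducible, then $\rk(\Omega|_L)\leq2-\kappa(R')$, so $R'=R$ and $V$ is the required solution. Irreducibility being an open condition, this proves case 1).

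$4^0$. Let $D_j$ be the space of classes of first order deformations of $V^j$ together with its flags, the quotients of the flags being kept fixed. Then $\dim D_j=2g(m^j)$. Indeed, local representations with such a flag form a smooth variety, the Springer resolution of the corresponding orbit closure. The restriction map $H^1(U,\End^0V^j)\to\oplus_xH^1(I_x,\End^0V^j)$ is onto, because $H^2_c(U,\End^0V^j)=0$. So the conditions are transversal, and the count of $1^0$ is exact.

$5^0$. We show that
\begin{equation}\label{upper}
\rk(\Omega|_L)\leq\sum_j2g(m^j).
\end{equation}
Let ${\mathfrak b}$ be the algebra of endomorphisms of the fibre preserving the composition series. For $x\in S$ let ${\mathfrak q}$ be the algebra of those preserving the local flag, and ${\mathfrak n}\subset{\mathfrak q}$ the ideal of those vanishing on its quotients.

A tangent vector to $Y$ is represented by a cocycle $c$ with values in ${\mathfrak b}$. The relative position of the two flags is constant, and $I_x$ acts on the quotients of the local flag through a fixed finite group. Hence on $I_x$ one can write $c=\partial b+u$, with $b\in{\mathfrak b}$ and with $u$ taking values in ${\mathfrak b}\cap{\mathfrak n}$. The local type being constant and the local flag canonical, $u=\partial d$ for some $d\in{\mathfrak q}$.

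For a second tangent vector use primes. Compute $H^2_c(U,E)=E$ by cochains of $\pi_1(U)$ relative to the groups $I_x$. Then $\Omega(c,c')$ is the class of $\tr(c\cup c')$ with local components $\tr((b+d)\cup c')$. One has $\tr(d\cup u')=0$, and $\tr(d\cup\partial b')=-\tr(u\cup b')$ because $\partial\tr(db')=0$. So the local components equal
\[ \tr(b\cup c')-\tr(u\cup b').\]
All entries now lie in ${\mathfrak b}$, so they may be replaced by their images in $\oplus_j\End V^j$, denoted by bars.

Suppose that the first vector maps to zero in $\oplus D_j$. Then $\bar c=\partial e$, where $e-\bar b$ preserves the induced local flag and $\bar u=\partial(e-\bar b)$. The same computation, read backwards, turns the local components into $\tr(e\cup\bar c')$. So the class is the coboundary of $\tr(e\cup\bar c')$, and $\Omega(c,c')=0$ for all $c'$. With $4^0$ this proves (\ref{upper}).

$6^0$. Suppose that $V$ is reducible. By (\ref{lower}) and (\ref{upper}), $\sum g(m^j)\geq g(m)$. Since $R'\leq R$, one passes from $m'$ to $m$ by repeatedly moving a unit from a component $(x,\rho,c)$ to a smaller component $(x,\rho,c')$. At each step some $m^j$ has its $c$-component larger than its $c'$-component; make the move in that $m^j$. This does not decrease $g(m^j)$, and $V^j$ remains a subordinate solution.

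We obtain $m=\sum m^j$ with $\sum g(m^j)\geq g(m)$, and each $m^j$ is solvable by case 1). In case 2) this is excluded. So $V$ is irreducible, and $3^0$ applies. \fin

\section{Proofs of Theorems \protect\ref{generic}, \protect\ref{nongeneric} and \protect\ref{tame}}\label{end}

By Lemma~\ref{fourier}, $\Psi$ does not break down on a solvable datum and takes it to a solvable one. So i) and ii) are necessary, for any eigenvalues.

Conversely, assume i) and ii). Then $\delta(R^*)=1$. If $n^*=1$, then $R^*$ is solvable; otherwise it has a subordinate solution by Theorem~\ref{exist}. By Lemma~\ref{fourier}, {\em conditions i) and ii) imply that $R$ has a subordinate solution.}

\medskip
{\em Proof of Theorem \ref{generic}:} For generic eigenvalues this subordinate solution is irreducible. Apply case 1) of Proposition~\ref{smoothing}. \fin

\medskip
{\em Proof of Theorem \ref{nongeneric}:}

$1^0$. By Lemma~\ref{fourier} we may assume that $R=R^*$ satisfies $(\omega_n)$. Suppose that $R$ is not solvable; we show that it is special. By Proposition~\ref{smoothing}, $m=m^1+\ldots+m^s$ with $s\geq2$ solvable summands and
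\[ 0\leq\sum_jg(m^j)-g(m)=s-1+\frac12\sum_j\langle m^j,m-m^j\rangle .\]
Hence, for some $j$, the vectors $A=m^j$ and $B=m-m^j$ satisfy $\langle A,B\rangle\geq-1$. Clearly $\delta(A)=\delta(B)=1$. The numbers $\kappa(A)$ and $\kappa(B)$ are even, because $2-\kappa(m^j)$ is the dimension of a symplectic space for every $j$.

$2^0$. Let $m'$ be an MV of rank $n'$ involving only constituents of $R$. By (\ref{art}),
\[ \langle m,m'\rangle\leq2nn'-\sum_{x,\rho,c}m'_{x,\rho,c}\Art(R_x\otimes\rho^\vee)\leq n'\Bigl(2n-\sum_xr_x\Bigr)\leq0 .\]
Thus $\kappa(A)=\langle m,A\rangle-\langle A,B\rangle\leq1$, so $\kappa(A)\leq0$. Likewise $\kappa(B)\leq0$.

$3^0$. The form is non-negative on vectors of rank $0$, since for $\dim\nu=0$ one has $-\Sw(\nu^\vee\otimes\nu)=\int_0^\infty\dim\Hom_{I^u}(\nu,\nu)\,du\geq0$. Let $n_A,n_B$ be the ranks of $A,B$. If both indices of rigidity were $\leq-2$, the value of the form on $A/n_A-B/n_B$ would be at most
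\[ -2/n_A^2-2/n_B^2+2/(n_An_B)<0 .\]
So one of them is $0$, and $R$ is special. \fin

\medskip
{\em Proof of Theorem \ref{tame}:} One implication is Remark~\ref{tamerem}, 1). Suppose that the complex DSP is solvable. Then $\delta(R)=1$. On tame data $\Psi$ is middle convolution, which preserves irreducibility over ${\bf C}$ and changes the local monodromy there by the same rules \cite{Ka1}. So ii) holds, and $R$ has a subordinate solution.

Regard MVs as dimension vectors of the star-shaped quiver attached to the classes. The necessity theorem of \cite{CBH} (Theorem 1.1) and \cite{Sh} states the following. If the complex DSP is solvable for $m$, then $m$ is a positive root, and $g(m)>\sum g(m^j)$ for every decomposition into at least two positive roots with $\delta(m^j)=1$.

Any solvable summand $m^j$ is solvable over ${\bf C}$. It is therefore such a root, since reordering the indices $c$ is given by the Weyl group. So case 2) of Proposition~\ref{smoothing} applies. \fin

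\end{document}
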